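\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Fpbar}{\overline{\mathbf F}_p}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gM}{\mathfrak M}
\newcommand{\rbar}{\overline r}
\newcommand{\epsbar}{\overline\varepsilon}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bv}{\mathbf v}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\val}{val}

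\begin{document}
\title[Serre weights in dimension three]{Serre weights and moduli stacks of three-dimensional Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Breuil--M\'ezard cycles on the moduli stack of three-dimensional mod~$p$ representations of the absolute Galois group of any $p$-adic field, for $p\ge5$ and all Serre weights. Outside an explicit list of weights, each cycle is a single irreducible component.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Irreducible components and Serre weights}
Let $K/\Qp$ be a finite extension, with residue field $k$, ramification degree $e$ and inertial degree $f$. Caraiani, Emerton, Gee and Savitt \cite{CEGS} built a moduli stack of two-dimensional mod~$p$ representations of $G_K$. They proved that its component attached to a non-Steinberg weight $\sigma$ consists of exactly the representations which have $\sigma$ as a Serre weight. Emerton and Gee \cite{EG23} then constructed stacks $\cX_d$ in every dimension, whose reduced substacks have one component $\cX(\sigma)$ for each Serre weight of $\GL_d(k)$.

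For $d=3$ and $p\ge5$, Bartlett, Le Hung and Levin \cite{BLL} show that there are unique cycles $\cZ_\sigma$ on $\cX_3$ solving the Breuil--M\'ezard equations in minimal regular weight. Under Taylor--Wiles hypotheses, they also show that the weights of an automorphic mod~$p$ representation are read off from the supports of these cycles. Accordingly, we call $\sigma$ a \emph{Serre weight} of $\rbar:G_K\to\GL_3(\Fpbar)$ if $\rbar$ lies in the support of $\cZ_\sigma$. Their theorem does not say which components occur in $\cZ_\sigma$. In this paper we determine this for every $K$ and every~$\sigma$.

Write $\sigma=F(\lambda)$, where $\lambda=(\lambda(i))_{i\in\Z/f}$, and the two \emph{gaps} $\lambda(i)_1-\lambda(i)_2$ and $\lambda(i)_2-\lambda(i)_3$ of each $\lambda(i)\in\Z^3$ lie in $[0,p-1]$. For a function $\iota:\Z/f\to\{1,2\}$ put
\[
\lambda^\iota(i)=\lambda(i)-
\begin{cases}
(p-1,0,0)&\text{if }(\iota(i),\iota(i+1))=(1,1),\\
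(p-1,0,-1)&\text{if }(\iota(i),\iota(i+1))=(1,2),\\
(p,p-1,0)&\text{if }(\iota(i),\iota(i+1))=(2,1),\\
(p-1,p-1,0)&\text{if }(\iota(i),\iota(i+1))=(2,2).
\end{cases}
\]
We call $\iota$ \emph{admissible} if for all $i$ the $\iota(i)$-th gap of $\lambda(i)$ is $p-1$, and the other gap is nonzero whenever $\iota(i)\ne\iota(i+1)$. Let $\cS(\sigma)$ consist of $\sigma$, the weights $F(\lambda^\iota)$ for admissible $\iota$, and, if all gaps are $p-1$, the character $F(\lambda-(p-1)(1,0,-1))$. These weights have different gaps, so they are distinct.

\begin{thm}\label{thm:main}
Let $p\ge5$. For every finite extension $K/\Qp$ and every Serre weight $\sigma$ of $\GL_3(k)$,
\[
\cZ_\sigma=\sum_{\sigma'\in\cS(\sigma)}\cX(\sigma').
\]
Thus the $\Fpbar$-points of $\cX(\sigma)$ are exactly the representations having $\sigma$ as a Serre weight if and only if there is no admissible $\iota$. This is the case as soon as some $\lambda(i)$ has no gap equal to $p-1$.
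\end{thm}

The constant functions $\iota$ give the analogue of the Steinberg weights of $\GL_2$, and correspond to the shifted weights of \cite{GHS}. The nonconstant ones have no counterpart for $\GL_2$, or when $f=1$. For example, let $f=2$, $\lambda(0)=(p-1+a,a,0)$ and $\lambda(1)=(p-1+a',p-1,0)$, with $1\le a,a'\le p-2$. Then $\cZ_{F(\lambda)}$ has a second component, with label $((a,a,1),(a'-1,0,0))$.

We deduce Theorem~\ref{thm:main} from a result about crystalline lifts. Call $i$ \emph{upper} for $\lambda$ if the gaps of $\lambda(i)$ are at most $p-2$ and have sum at least $p-1$. For a set $P$ of upper indices, define $\lambda^P$ by replacing $\lambda(i)=(a_1,a_2,a_3)$ with $(a_3+p-2,a_2,a_1-p+2)$ for each $i\in P$. The $F(\lambda^P)$ are the Jordan--H\"older factors of the reduction of the algebraic representation $V(\lambda)$, each occurring once \cite[Prop.~3.18]{Her}. Let $[\cX^\lambda]$ be the cycle of the special fibre of the crystalline stack whose Hodge type lifts $\lambda$ (see Section~\ref{subsec:notation}).

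\begin{thm}\label{thm:crys}
Let $p\ge 5$. For every $K$ and every $\lambda$ as above,
\[
[\cX^\lambda]=\sum_P\ \sum_{\sigma'\in\cS(F(\lambda^P))}\cX(\sigma').
\]
This cycle is multiplicity free. In particular, $\rbar$ has a crystalline lift of this Hodge type if and only if it lies on one of the listed components.
\end{thm}

\subsection{Earlier work}
For $K$ unramified and sufficiently generic weights, the equality $\cZ_\sigma=\cX(\sigma)$ is due to Le, Le Hung, Levin and Morra \cite{LLLM22}. In \cite[Rem.~1.4(3)]{BLL} a formula of the same four authors is announced for all weights when $K=\Qp$, along with forthcoming work on unramified $K$. Theorem~\ref{thm:main} agrees with that formula.

Several of our tools are borrowed. Chains of lattices were used to resolve crystalline stacks in \cite{Bar24,BLL}. The divisibility and congruence properties in Section~\ref{subsec:steps} are of the kind found for unramified $K$ in \cite{GLS,BGK}, and our basis of $H^1$ is in the spirit of \cite{CEGM}. The monodromy equations come from \cite{Kis06}, and were used to cut out deformation rings in \cite{LLLM18}. Torus-equivariant multiplicities were brought into this subject by Feng and Le Hung \cite{FL}.

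\subsection{An outline of the paper}
The multiplicity of $\cX(\sigma')$ in $[\cX^\lambda]$ can be computed at one general point $\rbar$ of $\cX(\sigma')$, and such an $\rbar$ is upper triangular. In Section~\ref{sec:chains} we attach to a crystalline lift a periodic chain of $ef$ lattices. The two extension classes of $\rbar$ have $2ef$ coordinates, each of which must be introduced at some step of the chain. In Section~\ref{sec:general} we show that a step introduces at most two of them. Equality therefore holds throughout, and very few chains remain.

In Section~\ref{sec:reflected} we eliminate one more family of chains, and compute tangent spaces. In Section~\ref{sec:monodromy} we lift the chains belonging to nonconstant $\iota$ to characteristic zero. Section~\ref{sec:BM} combines these local results with Taylor--Wiles patching. The results of \cite{BLL} are needed only for Theorem~\ref{thm:main}.

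\subsection{Notation and conventions}\label{subsec:notation}
Throughout, $p\ge5$. Our coefficient ring $\cO$ is the ring of integers of a finite extension of $\Qp$, which we enlarge freely. Its uniformiser is $\varpi$ and its residue field is $\F$.

\subsubsection*{Galois theory}
Number the embeddings $\kappa_i:k\to\F$ so that $\kappa_{i+1}^p=\kappa_i$, and let $\omega_i$ be the corresponding fundamental characters. The mod~$p$ cyclotomic character $\epsbar$ restricts to $\prod_i\omega_i^e$ on inertia. Let $\kappa_{i,1},\dots,\kappa_{i,e}$ be the embeddings of $K$ lifting $\kappa_i$, in any order. Fix a uniformiser $\pi$, with $\pi=p$ if $e=1$.

\subsubsection*{Roots}
Let $T\subset\GL_3$ be the diagonal torus. The positive roots are $\alpha_1=(1,-1,0)$, $\alpha_2=(0,1,-1)$ and $\theta=(1,0,-1)$. We index the off-diagonal entries of a matrix by roots. For a $T$-valued character $\chi$ and a root $\beta$, put $\chi_\beta=\beta\circ\chi$.

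\subsubsection*{$p$-adic Hodge theory}
The cyclotomic character has Hodge--Tate weight $+1$, and results from the literature are twisted or dualised to fit our conventions. Put $\mu(i,1)=\lambda(i)+\theta$, and $\mu(i,j)=\theta$ for $j>1$. The stack $\cX^\lambda$ classifies crystalline representations with weights $\mu(i,j)$ at $\kappa_{i,j}$. Its versal ring at $\rbar$ is the framed deformation ring $R^\lambda$ of \cite{Kis08}. This ring is reduced and $\cO$-flat with regular generic fibre, and if nonzero it has pure dimension $10+3ef$.

\section{Chains of Breuil--Kisin lattices}\label{sec:chains}
In this section we fix the points at which we will compute multiplicities, and introduce a partial resolution of their deformation rings.

\subsection{General points}
Fix a Serre weight $\sigma'=F(\lambda')$. Let $S$ be the set of simple roots $\alpha$ with $\langle\lambda'(i),\alpha\rangle=p-1$ for all $i$. Let $\cP=\cP(\sigma')$ be the family of upper triangular representations whose diagonal $\chi$ satisfies
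\[
\chi|_{I_K}=\prod_i\omega_i^{\lambda'(i)+e\theta},\qquad \chi_\alpha=\epsbar\ \text{ for }\alpha\in S,
\]
and $\chi_\beta\ne1,\epsbar$ for the roots $\beta$ outside the span of $S$. Note that $\chi|_{I_K}$ and $S$ determine~$\sigma'$.

A member of $\cP$ is given by the unramified part $t\in T$ of $\chi$, classes $c_l\in H^1(G_K,\chi_{\alpha_l})$ with $c_1\cup c_2=0$, and a point of a torsor under $H^1(G_K,\chi_\theta)$. The cup product condition is vacuous unless $\#S=2$. The family is irreducible, it has $3ef+3$ parameters when $S=\varnothing$, and its closure is $\cX(\sigma')$ \cite[\S5.5, Thm.~6.5.1]{EG23}.

We say that a property holds for \emph{general} $\rbar\in\cP$ if it holds outside the union of a proper closed subset and a set which meets each of the above torsors in finitely many affine hyperplanes. General points are Zariski dense. For general $\rbar$, the multiplicity of $\cX(\sigma')$ in $[\cX^\lambda]$ is $0$ if $R^\lambda=0$, and is $1$ if $R^\lambda$ is a power series ring over~$\cO$.

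\subsection{Chains}
Let $K_\infty=K(\pi^{1/p^\infty})$, let $u=[\pi^\flat]\in\Ainf$, and let $\zeta\in\cO_{C^\flat}$ generate $\Z_p(1)$. Fix $\tau$ in wild inertia with $\tau(\pi^\flat)=\zeta\pi^\flat$. Normalise the valuation of $C^\flat$ by $\val(u)=1$, and put
\[
b=\val(\zeta-1)=ep/(p-1).
\]
On $\Fpbar\otimes_kC^\flat$ we use the minimum of the valuations over all $k$-embeddings $\Fpbar\to C^\flat$.

A \emph{step} is a pair $s=(i,j)$ with $i\in\Z$ and $1\le j\le e$. We order the steps lexicographically and identify them with $\Z$. All data will have period $ef$. A step is \emph{long} if $j=1$, and then we set $m_s=p$. Otherwise it is \emph{short}, and $m_s=1$. Put $v_s=u-\kappa_s(\pi)$ and $E_{i,j}=v_{i,1}\cdots v_{i,j}$.

Let $\gM=\bigoplus_i\gM_i$ be the covariant Breuil--Kisin module of an $\cO$-point of $R^\lambda$. Put
\[
L_{i,0}=\Phi(\varphi^*\gM_{i-1}),\qquad L_{i,j}=\gM_i[E_{i,j}/E_{i,e}]\cap L_{i,0}[1/E_{i,j}],
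\]
so that $L_{i,e}=\gM_i$. For $s=(i,j)$ write $L_s^-=L_{i,j-1}$. These are free $\cO[[u]]$-modules, and $L_s$ is a modification of $L_s^-$ along $v_s=0$ with elementary divisors $v_s^{\mu(s)}$ in the generic fibre.

Chains of lattices of bounded height are parametrised by a projective $R^\lambda$-scheme, as in \cite[\S1]{Kis08} and \cite{BLL}. The construction above gives a section over $R^\lambda[1/p]$. Let $Y$ be its closure. It is reduced and $\cO$-flat, and $Y\to\operatorname{Spec}R^\lambda$ is projective, surjective, and an isomorphism after inverting $p$.

\begin{lem}\label{lem:bounds}
Consider a point of $Y$ with values in a finite local $\cO$-algebra, and a step $s$. Write $\mu=\mu(s)$.
\begin{enumerate}
\item If $M$ expresses a basis of $L_s$ in terms of a basis of $L_s^-$, then $v_s^{-\mu_3}M$ and $v_s^{\mu_1}M^{-1}$ are integral, and $\det M$ is a unit times $v_s^{\mu_1+\mu_2+\mu_3}$.
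\item The matrix of any $g\in G_K$ in a basis of $L_s$ is congruent to $1$ modulo $\varkappa_s=u([\zeta]-1)/E_s$. In a basis of $L_{i,0}$ it is congruent to $1$ modulo $u^p([\zeta]-1)$.
\item Let $s$ be long, and let $1+\varkappa_sH$ be the matrix of $\tau$ on $L_s$. Modulo $\varpi$ and the maximal ideal of $\Ainf$, the characteristic polynomial of $H$ is $\prod_l(X-\mu_l)$.
\end{enumerate}
\end{lem}

\begin{proof}
First take an $\cO$-point. Then (1) is clear. For $L_{i,e}$, part (2) is \cite[Cor.~5.10]{GLS} (see also \cite[Thm.~2.1.12]{Bar20}), and applying $\varphi$ gives it for $L_{i,0}$. It follows for $L_s$ after inverting either $E_s$ or $E_{i,e}/E_s$. These two elements form a regular sequence, so it follows for $L_s$.

For (3), compute in the completed local ring of the generic fibre along $v_s=0$, in bases with $M=v_s^\mu$. The matrix of $\tau$ on $L_s^-$ is $1$ modulo $v_s$, and $\tau(v_s)=(1+\varkappa_s)v_s$. So $H$ modulo $v_s$ has eigenvalues $((1+\varkappa_s)^{\mu_l}-1)/\varkappa_s$, which reduce to the $\mu_l$.

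Since $Y$ is reduced and flat, any point as in the statement lifts to a reduced finite flat $\cO$-algebra $B$. What we have proved amounts to the vanishing of elements of $Q\otimes B$ for various flat $\cO$-modules $Q$, and this can be checked on the normalisation of $B$.
\end{proof}

\section{Chains over a general point}\label{sec:general}
We now classify the closed points of $Y$ when $\rbar$ is a general point of $\cP$. We use only the two rank two subquotients of $\rbar$.

\subsection{Extensions of characters}
The \'etale $\varphi$-module of a character $\chi$ has components $u^{\Gamma_i}\Fpbar((u))\,\be_i$. Here $\Gamma_i$ is a coset of $\Z$ in $\frac1{p^f-1}\Z$ with $p\Gamma_{i-1}\subset\Gamma_i$, and $\tau$ fixes $\be_i$. We have $\Phi(\be_{i-1})=\be_i$, except for one $i\in\Z/f$ of our choosing, where there is a scalar factor $t$. Write $\varphi_t$ for the resulting operator on tuples of series.

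An \emph{orbit} is a class of pairs $(i,a)$, with $i\in\Z/f$ and $0\ne a\in\Gamma_i$, under $(i,a)\sim(i+1,pa)$. The group $H^1(G_{K_\infty},\chi)=\operatorname{coker}(\varphi_t-1)$ has a basis consisting of one monomial from each negative orbit, together with the unramified class if $\chi=1$.

Put
\[
w(a)=\val((\tau-1)u^a)=a+p^{v_p(a)}b.
\]
Since $p\mid b$, the map $w$ preserves $v_p$. It is therefore a bijection from $\Gamma_i\smallsetminus\{0\}$ to $(\Gamma_i+b)\smallsetminus\{0\}$. In particular $\val((\tau-1)\xi)$ is the minimum of $w$ on the support of $\xi$. Call an exponent $a$, or its orbit, \emph{essential} if $a<0<w(a)$. The $ef$ essential orbits are represented by the sets
\[
J_i=\Gamma_i\cap(-b,-b/p]=\{q_i-e+1,\dots,q_i\}.
\]

\begin{lem}\label{lem:H1}
Let $\psi$ be supported on the $J_i$, and let $\Psi$ be the formal sum $\sum_{m\ge0}\varphi_t^m\psi$. The extension $\Phi(\bff)=\bff+\psi\be$ comes from a class in $H^1(G_K,\chi)$ for which
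\[
\tau\bff=\bff-((\tau-1)\Psi)\be.
\]
The group $H^1(G_K,\chi)$ is spanned by these classes, the unramified class if $\chi=1$, and the Kummer class of $\pi$ if $\chi=\epsbar$. The last of these vanishes on $G_{K_\infty}$, and adds a term of valuation $0$ to the coefficient of $\be$ in $\tau\bff$. In particular, restriction to $G_{K_\infty}$ is injective if $\chi\ne\epsbar$.
\end{lem}

\begin{proof}
For $g\in G_K$ the series $(g-1)(\Psi\be)$ converges. It is the unique element of positive valuation which makes the action of $g$ commute with $\Phi$, so we obtain a group action. Now count dimensions using the Euler characteristic formula. Finally, a nonzero element fixed by $\varphi_t$ has valuation~$0$.
\end{proof}

\subsection{Levels and slots}
Fix a general $\rbar\in\cP$ and an $\Fpbar$-point of $Y$. The flag of $\rbar$ filters each $L_s$. The graded pieces of $L_s$ are $u^{\nu(s)}$ times those of $L_s^-$, for some $\nu(s)\in\Z^3$. We call $\nu$ the \emph{type} of the chain. We have $\chi|_{I_K}=\prod_{i,j}\omega_i^{\nu(i,j)}$.

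If the graded pieces of $L_s$ are spanned by $u^{a_l}\be_l$ for $l=1,2,3$, then the \emph{level} of $L_s$ for a positive root $\beta$ is $n_s=\langle a,\beta\rangle$. We put $B_s=n_s+b+1-j$. The root will be clear from the context.

We compare different steps by \emph{transport}. On entering a long step, this multiplies exponents by $p$ and applies $\varphi_t$ to series. On entering a short step it does nothing. A superscript $-$ denotes the transport to step $s$ of a quantity at step $s-1$. Thus
\begin{equation}\label{eq:levels}
n_s-n_s^-=\langle\nu(s),\beta\rangle,\qquad B_s-B_s^-=\langle\nu(s),\beta\rangle-m_s.
\end{equation}

Let $\alpha$ be a simple root, and write the corresponding extension as in Lemma~\ref{lem:H1}. Up to twist, the subquotient of $L_s$ is spanned by $u^{n_s}\be$ and some $\bff+x\be$. Let $\xi_s$ be the part of $x-\Psi$ with exponents less than $n_s$. Apart from a constant term when $\chi_\alpha=1$, the series attached in this way to $L_s^-$ is $\xi_s^-$. Lemma~\ref{lem:bounds}(2) gives
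\begin{equation}\label{eq:galois}
w(a)\ge B_s\ \text{ for all }a\ne 0\text{ in the support of }\xi_s,\qquad\text{and }B_s\le0\text{ if }\alpha\in S.
\end{equation}
In particular, at a long step all exponents of $\xi_s$ are divisible by $p$.

Define the \emph{rise} $U_s$ by letting $n_s-U_s$ be the largest $m\le\min(n_s,n_s^-)$ with $\xi_s\equiv\xi_s^-\pmod{u^m}$. The \emph{slots} of $s$ are the exponents in $[n_s-U_s,n_s)$, where at a long step we keep only those divisible by $p$. An exponent in the support of $\xi_s$ which is not a slot has the same coefficient in $\xi_s^-$.

Every essential orbit occurs in $\Psi$, because $\rbar$ is general. So the transports of an essential exponent eventually stay in the support of the $\xi_s$, and the last time they enter it is at a slot. Hence each simple root has \emph{at least $ef$ slots per period}.

\subsection{The possible steps}\label{subsec:steps}

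\begin{lem}\label{lem:steps}
A step has at most two slots, counting both simple roots. If it has two, then with $\mu=\mu(s)$ and $\nu=\nu(s)$ it is one of the following.
\begin{itemize}
\item \emph{Ordinary:} $\nu=\mu$. Each simple root has the slot $n_s^-$.
\item \emph{Reflected:} $s=(i,1)$ with $i$ upper, and $\nu=(\mu_3+p,\mu_2,\mu_1-p)$. Each simple root has the slot $n_s^-$.
\item \emph{$l$-twisted:} $\nu$ is the reflection of $\mu$ in $\alpha_l$. The root $\alpha_l$ has no slot, and the other has the slots $n_s^-$ and $n_s^-+m_s$.
\item \emph{Folded:} $s$ is long, and $\nu=(\mu_1-p,\mu_3+p,\mu_2)$ or $(\mu_2,\mu_1-p,\mu_3+p)$. The simple root with $\langle\nu,\alpha\rangle<0$ has the slot $n_s^--p$, and the other has the slot $n_s^-$. Both rises are less than $p$, and $2-p\le\langle\nu,\theta\rangle\le0$.
\end{itemize}
\end{lem}

\begin{proof}
Take $M$ upper triangular with diagonal $u^\nu$. Let $a$ and $a'$ be the least valuations of entries in its upper left and lower right $2\times2$ blocks. The rises for $\alpha_1$ and $\alpha_2$ are $U=\nu_1-a$ and $U'=\nu_2-a'$.

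The product of an entry from each block is either a multiple of $M_{22}$ by an entry, or a $2\times2$ minor, or a minor plus $M_{13}M_{22}$. By Lemma~\ref{lem:bounds}(1), $a+a'\ge\mu_3+\min(\mu_2,\nu_2)$. Hence
\begin{equation}\label{eq:rises}
U+U'\le\max(\nu_1-\mu_3,\ \mu_1-\nu_3)\le\mu_1-\mu_3.
\end{equation}
For a short step the bound is $2$. Equality forces $\nu_1=1$ or $\nu_3=-1$, which gives the listed cases.

Let $s$ be long, so that $\mu_1-\mu_2$ and $\mu_2-\mu_3$ lie in $[1,p]$. If a rise is positive, then $n_s-U_s$ is either $n_s^-$ or an exponent of $\xi_s-\xi_s^-$, so it is divisible by $p$. Thus there are $\lceil U/p\rceil+\lceil U'/p\rceil$ slots. By Lemma~\ref{lem:bounds}(3), $\nu$ is congruent modulo $p$ to a permutation of $\mu$. Its entries lie in $[\mu_3,\mu_1]$ and have the same sum as those of $\mu$. So if one entry is $\mu_1$ or $\mu_3$, then $\nu$ is a permutation of $\mu$. Otherwise it is a permutation of $(\mu_3+p,\mu_2,\mu_1-p)$.

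Suppose $U>p$. Then $\nu_1>\mu_3+p$, so $\nu_1=\mu_1$. The integrality of $u^{\mu_1}M^{-1}$ gives $a=\nu_2$, so $\nu_2=\mu_3$. Then $U'=0$ by \eqref{eq:rises}, and $s$ is $2$-twisted. The case $U'>p$ is dual.

It remains to treat $0<U,U'\le p$. The integers $d=U-\langle\nu,\alpha_1\rangle$ and $d'=U'-\langle\nu,\alpha_2\rangle$ are nonnegative multiples of $p$. If both vanish, then $\nu$ is strictly decreasing, and $s$ is ordinary or reflected.

If $d\ge p$, then $\nu_2=a+d\ge\mu_3+p\ge\mu_2$. So \eqref{eq:rises} reads $\nu_1\le\mu_1-d-d'$. Since $\nu_1>a\ge\mu_3$, we get $d=p$ and $d'=0$. Now $\mu_3<\nu_1\le\mu_1-p$ and $\nu_3<\nu_2<\nu_1+p$. The only possibility is $\nu=(\mu_1-p,\mu_3+p,\mu_2)$, with $\mu_2-\mu_3<p$ and $\mu_1-\mu_3>p$. The remaining assertions about folded steps follow. The case $d'\ge p$ is dual.
\end{proof}

There are at least $2ef$ slots per period, so every step has exactly two. Consequently, for each simple root, \emph{the slots represent each essential orbit exactly once, and all transports of a slot remain in the support}.

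\subsection{The possible types}
Let $\iota$ be admissible. Put $k(i,1)=\iota(i)$, and $k(i,j)=\iota(i+1)$ for $j>1$. Then $\langle\mu(s),\alpha_{k(s)}\rangle=m_s$ for all $s$. Let $\nu^\iota$ be the type in which $s$ is $k(s)$-twisted if $k(s)\ne k(s-1)$, and is ordinary otherwise. Using $\omega_{i+1}^p=\omega_i$, one checks that
\[
\prod_{i,j}\omega_i^{\nu^\iota(i,j)}=\prod_i\omega_i^{\lambda^\iota(i)+e\theta}.
\]

\begin{prop}\label{prop:types}
One of the following holds.
\begin{enumerate}
\item[(I)] All steps are ordinary or reflected, and $\langle\lambda(i),\alpha\rangle=p-1$ for all $i$ and all $\alpha\in S$.
\item[(II)] $S=\varnothing$, and $\nu=\nu^\iota$ for a nonconstant admissible $\iota$.
\item[(III)] $S=\varnothing$, $e=1$, no step is twisted, and some step is folded.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Short steps.} A short step which lowers the level cannot follow a short step which has a slot for the same root, since that slot would leave the support. So if $(i,j)$ is $l$-twisted with $j\ge3$, then $(i,2)$ and $(i,3)$ are both $l$-twisted. For the other root, \eqref{eq:galois} at $(i,3)$ then makes both slots $n_{i,1}$ and $n_{i,1}+1$ divisible by $p$, which is absurd. Thus twisted steps have $j\le2$.

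\emph{Upper bounds.} Fix a simple root $\alpha$. The levels and slots of the steps $(i+1,j)$ are at least $pn_{i,e}-p-1$. By induction, an exponent $a\le n_{i,e}-2$ is never transported to a later slot. On the other hand, an essential exponent at step $s$ which is never transported to a later slot is already in the support of $\xi_s$, so it satisfies $w(a)\ge B_s$. We deduce that
\begin{equation}\label{eq:upper}
n_{i,1}\le pq_{i-1}+p,\qquad\text{and}\qquad n_{i,e}\le q_i\ \text{ if }e\ge2.
\end{equation}
Indeed, if the first inequality fails, then $a=w^{-1}(pq_{i-1}+p+b)\le pq_{i-1}$ gives a contradiction at $(i,1)$. If the second fails, then $a=w^{-1}(q_i+b+1-e)\le q_i+1-e$ gives one at $(i,e)$.

\emph{Late roots.} Let $I_i$ consist of the slots of the short steps $(i,j)$, together with $p^{-1}$ times the slots of $(i+1,1)$. Write $n=n_{i,e}$. The former make up an interval $[n-r,n)$ with $r\le e$. The latter contribute $\varnothing$, $\{n\}$, $\{n,n+1\}$, or (only if $r=0$) $\{n-1\}$.

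By \eqref{eq:upper}, the elements of $I_i$ are at most $q_i$. Since $n_{i,e}-pn_{i-1,e}\le2p+e$ for all $i$, they are at least $-b-2p/(p-1)$. An essential exponent which is at most $-b$ is divisible by $p$. So the only possible element of $I_i$ outside $J_i$ is $pq_{i-1}$. Say that $\alpha$ is \emph{late at $i$} if $pq_{i-1}\in I_i$.

The $I_i$ represent each essential orbit once. So $I_i$ is obtained from $J_i$ by adding $pq_{i-1}$ if $\alpha$ is late at $i$, and removing $q_i$ if $\alpha$ is late at $i+1$. The sets $I_i$ for the two roots have $2e$ elements in total. Hence the number of roots which are late at $i$ does not depend on $i$.

\emph{The case $e\ge2$.} Suppose $\langle\nu(i+1,1),\alpha\rangle<0$. Then $\max I_i=n_{i,e}-1<q_i$, so $\alpha$ is late at $i+1$ and $n_{i,e}=q_i$. This gives
\[
pq_i=\min I_{i+1}\le n_{i+1,1}<pn_{i,e}=pq_i,
\]
which is impossible. So all long steps are ordinary or reflected. Counting $I_i$, we see that $(i,2)$ is $l$-twisted exactly when $\alpha_l$ is late at $i+1$ but not at $i$. If $\alpha$ is late at $i$, then $n_{i,1}=\min I_i=pq_{i-1}$. So $p$ divides $\langle\nu(i,1),\alpha\rangle$, and therefore $\langle\lambda(i),\alpha\rangle=p-1$.

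\emph{The case $e=1$.} Counting $I_i$, step $i+1$ is $l$-twisted exactly when $\alpha_l$ is late at $i+1$ but not at $i$. Suppose that $\alpha$ is late at $i$. If step $i+1$ were folded, then $\alpha$ would also be late at $i+1$. The slot of that step would be $p^2q_{i-1}\le pq_i-p\le n_{i+1}-p$, so its rise would be at least $p$. This contradicts Lemma~\ref{lem:steps}. So if any root is ever late, there are no folded steps. As before, $n_i=pq_{i-1}$ and $\langle\lambda(i),\alpha\rangle=p-1$.

\emph{Conclusion.} If the set of late roots is independent of $i$, there are no twisted steps. Otherwise exactly one root $\alpha_{\iota(i)}$ is late at each $i$, and $\nu=\nu^\iota$. To see that $\iota$ is admissible, suppose $\iota(i)\ne\iota(i+1)$ and take $\alpha=\alpha_{\iota(i+1)}$. The next step lowers the level to the transport of $n_{i,1}-1$. The top slot $n_{i,1}-\langle\mu(i,1),\alpha\rangle$ of $(i,1)$ survives this, so $\langle\mu(i,1),\alpha\rangle\ge2$, as required.

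Finally let $\alpha\in S$. Then $q_i=-b/p$, so \eqref{eq:galois} gives $n_{i,e}\le q_i-1$ for all $i$. If $\alpha$ is not late at $i+1$, then $q_i\in I_i$, so $(i+1,1)$ has two slots for $\alpha$. Then $e=1$ and $\iota$ is nonconstant. But at a place where $\alpha$ becomes late we have $n_{i+1}=pq_i$ and $n_i=q_i+1$, a contradiction. So $\alpha$ is always late, and we are in case (I).
\end{proof}

\section{Reflected and folded steps}\label{sec:reflected}
The remaining questions involve the $(1,3)$ entry of $\rbar$. In this section we rule out case (III), and show that $R^\lambda$ is a power series ring in case (I).

\subsection{The action of $\tau$}
Assume that $S=\varnothing$ and that no step is twisted. Suppose that some step is reflected or folded. Number it $0$, and place the factor $t$ at this step.

Work in a basis adapted to the flag and lifting $\be_1,\be_2,\be_3$. Up to a diagonal matrix of powers of $u$, the lattice $L_s$ is given by an upper unipotent matrix $X_s$, whose simple root entries we take to be $\Psi+\xi_s$. Let $X_s^-$ be the resulting matrix for $L_s^-$. Let $x_s,y_s,z_s$ be the $(1,2)$, $(2,3)$ and $(1,3)$ entries of $(X_s^-)^{-1}X_s$.

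Then $x_s$ and $y_s$ are monomials supported on the slots. Up to powers of $t$, their coefficients are the coordinates of $c_1$ and $c_2$. (The $\xi_s$ have no constant term, as $t^{\alpha_l}\ne1$.) Put $z_s^\circ=z_s-x_sy_s$ at a folded step with $\langle\nu,\alpha_2\rangle<0$, and $z_s^\circ=z_s$ otherwise. By Lemma~\ref{lem:bounds}(1), the exponents of $z_s^\circ$ are at least $n_s^-$ at an ordinary step, and greater than $n_s^--p$ at any other. Here, and in the rest of this subsection unless we say otherwise, $n_s$ and $B_s$ refer to $\theta$.

Let $g_1,g_2,g_3$ be the $(1,2)$, $(2,3)$ and $(1,3)$ entries of the matrix of $\tau$ in the basis $X_s$. Then $g_1$ and $g_2$ are the series $(\tau-1)\xi_s$ for the two simple roots, and
\begin{equation}\label{eq:g3}
g_3=g_3^-+(\tau-1)z_s+g_1^-\tau(y_s)-x_sg_2,\qquad \val(g_3)\ge B_s.
\end{equation}
At a reflected step, all the terms on the right other than $(\tau-1)z_s$ have valuation at least $B_s^-=n_s^-+p+b>B_s$. So $z_s$ has no exponent prime to $p$ below $n_s$, and we may take it to be a multiple of $u^{n_s^-}$. Then $\val(g_3)\ge B_s^-$.

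\begin{lem}\label{lem:corner}
For general $\rbar$ no step is folded, and $\val(g_3)=B_s^-$ at each reflected step $s$.
\end{lem}

\begin{proof}
We treat folded steps first, so that in the reflected case we may assume there are none. Put $\gamma=B_0^--p$ if step $0$ is folded, and $\gamma=B_0^-$ if it is reflected. In the first case $\val(g_3^-)>\gamma$ at step $0$. In the second we assume, for a contradiction, that $\val(g_3)>\gamma$ at step $0$.

If $\gamma\ne0$, let $a=w^{-1}(\gamma)$. Since $p\mid\gamma$ and $pb\ge p+b$, we have $a\le n_0^--p$ in the folded case and $a\le n_0^-$ in the reflected case. Always $\langle\nu(s),\theta\rangle\ge2-p$, so all levels are less than $1$. They are negative if there are no folded steps. Hence $a<0$, and the transports of $a$ stay below the levels. So they do not occur in $z_s^\circ$ for $s\ge1$, nor in $z_0^\circ$ in the folded case.

\emph{Suppose $\gamma>0$}, so that $a$ is essential. Take two members of $\cP$ with the same $(t,c_1,c_2)$, each carrying a chain of this type with the stated property. They differ by a class $c\in H^1(G_K,\chi_\theta)$. Subtract the $(1,3)$ entries of their matrices $X_s$, and then subtract the series $\Psi$ of $c$. This gives series $\xi_s$ with
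\[
(\tau-1)\xi_s=g_3-g_3',\qquad \xi_s-\xi_s^-=z_s-z_s'.
\]
The exponent $a$ is absent from $\xi_0^-$ in the folded case, and from $\xi_0$ in the reflected case. Its transports are never introduced later. So the coordinate of $c$ on the orbit of $a$ vanishes. The representations in question therefore lie in one affine hyperplane of each torsor, and are not general.

\emph{Suppose $\gamma\le0$}, and let $\gamma_s$ be its transport to step $s$. Note that $\gamma_0\ge B_0$. Let $s$ be the least index in $[1,ef-1]$ with $\gamma_s<B_s$, and put $s=ef$ if there is none.

In the first case, $\gamma_s-B_s^-$ is a nonnegative multiple of $m_s$, and by \eqref{eq:levels} it is less than $\langle\nu(s),\theta\rangle-m_s\le m_s$. So it vanishes, and $s$ is ordinary. In the second case $p^f\gamma\ge B_0^-\ge\gamma$, so $\gamma=0$ and step $0$ is reflected. In both cases $s$ is not folded, $\gamma_s=B_s^-$, and $\val(g_3)>\gamma_s$ at step $s$.

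Embed $\Fpbar$ in $C^\flat$. Since $w$ is injective, there is an $\Fpbar$-linear functional $\ell$ on $C^\flat$ with the following properties: it kills all elements of valuation greater than $\gamma_s$; it kills each $(\tau-1)u^{a'}$ with $w(a')\ne\gamma_s$; and it is nonzero on elements of valuation $\gamma_s$.

Transport the equations \eqref{eq:g3} to step $s$, for the steps $1,\dots,s$ and also for step $0$ in the folded case. Add them and apply $\ell$. The terms in $g_3$ and $z^\circ$ drop out. What remains is a polynomial relation between $t^{\alpha_1}$, $t^{\alpha_2}$ and the coefficients of the $x$'s and $y$'s. It suffices to show that this polynomial is nonzero.

Set $t^{\alpha_1}=0$, and set $x_{s'}=0$ for $s'\not\equiv s\pmod{ef}$. The polynomial becomes $-\ell(x_sg_2)$. Indeed, if $s<ef$, then up to step $s$ every $g_1^-$ is divisible by $t^{\alpha_1}$. If $s=ef$, then $g_1^-$ at step $s$ and the transports of all the earlier terms are divisible by $t^{\alpha_1}$.

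Now consider the root $\alpha_2$. Let $s'<s$ be the last long step with $p\nmid\langle\nu(s'),\alpha_2\rangle$; step $0$ is one such step. The level $n_{s'}$ is prime to $p$, so $w(n_{s'})=B_{s'}$, and its transport is the slot of $s'+1$. By \eqref{eq:levels}, $B_{s'}$ transports to $B_s^-$. So if all the $y$'s are nonzero, $g_2$ has valuation exactly $B_s^-$ for $\alpha_2$. Then $\val(x_sg_2)=\gamma_s$, and $\ell(x_sg_2)\ne0$.
\end{proof}

\subsection{Tangent spaces}
From now on $\rbar$ is general, so only cases (I) and (II) occur. Let $A=\Fpbar$ or $\Fpbar[\epsilon]/\epsilon^2$. Call an $A$-point of $Y$ \emph{triangular} if it has a $\Phi$-stable flag lifting that of $\rbar$, and bases adapted to this flag in which each transition matrix is $Q_su^{\nu(s)}$, with $Q_s$ upper unipotent over $A[[u]]$. Closed points are triangular, by Lemma~\ref{lem:bounds}(1) and the discussion following \eqref{eq:g3}.

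\begin{lem}\label{lem:unique}
Two triangular $A$-points of the same type, for the constant representation and the constant flag, are equal.
\end{lem}

\begin{proof}
Consider the simple roots first, and then $\theta$. For each root the two chains differ by Laurent polynomials $Z_s$, taken modulo $u^{n_s}$. These satisfy $Z_s\equiv Z_s^-\pmod{u^{\min(n_s,n_s^-)}}$, and $w\ge B_s$ on their supports.

A term can be lost only when a level drops. This happens only in case (II), after a long step $s$, and it affects only the exponent $n_s-1$. By admissibility that exponent is prime to $p$, so it is absent from $Z_s$. Hence every term persists for ever, and so has exponent $0$. This is impossible in case (I), where the levels are negative, and in case (II), where $t^\beta\ne1$.
\end{proof}

The type determines $\chi|_{I_K}$. In case (I), let $P$ be the set of $i$ for which $(i,1)$ is reflected. If $P\ne\varnothing$, then $\sigma'=F(\lambda^P)$. If $P=\varnothing$, then $\sigma'$ is one of the elements of $\cS(F(\lambda))$ not coming from a nonconstant $\iota$; we call these elements \emph{ordinary}. In case (II), $\sigma'=F(\lambda^\iota)$. All these weights are distinct, so $\sigma'$ determines the type. By Lemma~\ref{lem:unique}, $Y$ has at most one closed point.

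\begin{lem}\label{lem:smooth}
Suppose that $Y\ne\varnothing$ and that all its $\Fpbar[\epsilon]$-points are triangular. Then $R^\lambda$ is a power series ring over $\cO$.
\end{lem}

\begin{proof}
Take an $\Fpbar[\epsilon]$-point and $g\in G_K$. The displacement of the flag by $g$ is fixed by $\Phi$. If it is nonzero, its lowest nonzero graded piece, say for $-\beta$, has valuation $0$. But by Lemma~\ref{lem:bounds}(2) this valuation is at least $b+1-e-n_{i,e}$, which is positive. So the flag is $G_K$-stable. Similarly, a rank one lattice carries at most one action satisfying Lemma~\ref{lem:bounds}(2). So the diagonal characters are unramified twists of $\chi$.

Let $\mathfrak u$ and $\mathfrak t$ be the strictly upper triangular and the diagonal matrices. The connecting map
\begin{equation}\label{eq:obstruction}
H^1_{\mathrm{ur}}(G_K,\mathfrak t)\longrightarrow H^2(G_K,\mathfrak u)
\end{equation}
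is surjective. Indeed, by Tate duality $H^2(G_K,\chi_\theta)$ maps to zero because $c_1\ne0$, and for $\alpha_l\in S$ the general class $c_l$ pairs nontrivially with the unramified class. By the Euler characteristic formula, the first order framed lifts with a flag whose diagonal is an unramified twist of $\chi$ form a space of dimension $9+3ef$.

If the lift is constant, then so is the flag, because $c_1$ and $c_2$ are ramified. The chain is then constant by Lemma~\ref{lem:unique}. Hence the fibre of $Y$ is a reduced point, and $Y=\operatorname{Spec}R^\lambda$. The tangent space of $R^\lambda/\varpi$ has dimension at most $9+3ef=\dim R^\lambda/\varpi$, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:typeI}
In case \emph{(I)}, $R^\lambda$ is a power series ring over $\cO$. If $\sigma'$ is an ordinary element of $\cS(F(\lambda))$, then $R^\lambda$ is nonzero and has an ordinary point.
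\end{prop}

\begin{proof}
Take an $\Fpbar[\epsilon]$-point of $Y$. Say that a lift of the flag of $L_{s-1}$ \emph{passes} step $s$ if, in a basis of $L_s^-$ adapted to it, the transition matrix can be taken to be $Qu^{\nu(s)}$ with $Q$ integral and upper unipotent. It then induces a lift of the flag of $L_s$. We claim that every lift passes every step.

In any adapted basis the transition matrix has the form $\overline Q(1+\epsilon W)u^\nu$, where $W_{lm}$ has exponents less than $\nu_l-\nu_m$. Lemma~\ref{lem:bounds}(1) gives
\[
\val(W_{lm})\ge\max(\mu_3-\nu_m,\ \nu_l-\mu_1),
\]
and shows that the trace of $W$ is integral. This proves the claim for an ordinary step.

At a reflected step it gives $\val(W_{31})\ge-p$, and $\val(W_{lm})>-p$ for the other entries. The matrix $\overline Q$ is constant. After changing the basis by $\overline Q$, the matrix $G$ of $\tau$ on $L_s^-$ is $1$ modulo $u^{p+b}$. Its matrix on $L_s$ is
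\[
u^{-\nu}\Bigl(G+\epsilon\bigl((\tau-1)W+(G-1)\tau(W)-W(G-1)\bigr)\Bigr)\tau(u^\nu).
\]
By Lemma~\ref{lem:bounds}(2), $W$ has no negative exponent prime to $p$. So $W$ is integral and strictly upper triangular, apart from a term $\eta u^{-p}$ in position $(3,1)$.

Let $H$ be the residual matrix of Lemma~\ref{lem:bounds}(3). Modulo $\epsilon$ it is diagonal, with distinct entries $\nu_l$. Its characteristic polynomial is constant, so its diagonal is constant. But the coefficient of $\epsilon$ in $H_{11}$ is the residue of $\eta G_{13}/(u^p(\zeta-1))$, and $\val(G_{13})=p+b$ by Lemma~\ref{lem:corner}. So $\eta=0$, and the claim is proved.

Going once around the period now gives an affine map from the space of lifts of the flag to itself. Its linear part is triangular. On the graded piece for $-\beta$ it acts by $\varphi_t^f$, on series with positive exponents. So the map has a fixed point, the $\Fpbar[\epsilon]$-point is triangular, and Lemma~\ref{lem:smooth} applies.

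For the last assertion, lift $\chi$ to a crystalline character with weights $\mu(i,j)$. The surjectivity of \eqref{eq:obstruction} shows that $\rbar$ has an upper triangular lift whose diagonal is an unramified twist of this character. The lift is ordinary. No ratio of consecutive characters is cyclotomic: for $\alpha\notin S$ look at its reduction, and for $\alpha\in S$ at its weights. So the lift is crystalline \cite[Lem.~3.1.4]{GG}.
\end{proof}

\section{The monodromy equations}\label{sec:monodromy}
Fix a nonconstant admissible $\iota$, and put $\nu=\nu^\iota$. In this section we prove the following.

\subsection{The equations}

\begin{prop}\label{prop:typeII}
For general $\rbar\in\cP(F(\lambda^\iota))$, the ring $R^\lambda$ is a nonzero power series ring over $\cO$.
\end{prop}

Number the steps so that $k(0)=1$ and $k(1)=2$. Let $R_s$ be the set of roots $\beta$ with $\langle\nu(s),\beta\rangle>0$. Its highest root $\theta_s$ is $\theta$ if $s$ is ordinary, and $\alpha_{k(s-1)}$ if $s$ is twisted.

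Consider the chains with transition matrices $Q_sv_s^{\nu(s)}$. Here $Q_s$ is unipotent, its $\beta$-entry is a polynomial in $v_s$ of degree less than $\langle\nu(s),\beta\rangle$ for $\beta\in R_s$, and its other off-diagonal entries vanish. Before step $1$ we also insert a change of basis $t^{-1}$, with $t\in T$. Each such chain defines a Breuil--Kisin module.

Our coordinates are $t$ and the coefficients of the $Q_s$. If $e=1$, we write $Q_s=Q_s(0)Q_s^+$, where $Q_s(0)$ is the value at $v_s=0$. We then require the coefficients of $v_s^m$ in $Q_s^+$ to be divisible by $p$ for $0<m<p$, and use their quotients by $p$ as coordinates. For any $e$, a coordinate at a long step is \emph{auxiliary} if its degree is prime to $p$.

A connection compatible with Frobenius, with matrix $N_s\,du/E_s$ on $L_s$, obeys the following recursion. At a short step put $N_s^-=N_{s-1}$. At a long step put $N_s^-=cu^{p-1}\varphi(N_{s-1})$, where $c=p/\varphi(E_{s-1})$. For $s=1$, also apply $\Ad(t)$. Then
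\begin{equation}\label{eq:N}
\begin{gathered}
N_s=\Ad(v_s^{-\nu(s)})(v_s\Xi_s)+(E_s/v_s)\,\nu(s),\\
\Xi_s=Q_s^{-1}N_s^-Q_s+(E_s/v_s)\,Q_s^{-1}\frac{dQ_s}{du}.
\end{gathered}
\end{equation}
Poles in $N_s$ come from the terms of degree at most $\langle\nu(s),\beta\rangle-2$ in the $\beta$-entry of $\Xi_s$, for $\beta\in R_s$.

The \emph{truncated recursion} discards these terms. If $e=1$, we first subtract from the $\theta_s$-entry the multiple of $cu^{p-1}$ which kills its term of degree $p-1$, and we count that multiple as the discarded coefficient in this degree. The \emph{equations} say that the discarded coefficients vanish, for a periodic solution of the truncated recursion. The number of coordinates exceeds the number of equations by $3ef+3$.

Let $I_r$ be the set of analytic functions on the disc $|u|\le|\pi|$ of norm at most $|p|^r$. Put $\Lambda=\cO[[u]]+I_{1-1/2e}$ if $e\ge2$, and $\Lambda=\cO+I_1$ if $e=1$.

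\begin{lem}\label{lem:integral}
One period of the truncated recursion preserves $M_3(\Lambda)$, and modulo $\varpi$ it takes values in a fixed finite-dimensional subspace. The equations are integral. If $e=1$, those of degree at most $p-2$ are divisible by $p$, and we divide them by $p$.

Let $\widetilde N_s=\Ad(Q_s(0)^{-1})N_{s-1}(0)$, with $\Ad(t)$ inserted if $s=1$. The following hold modulo~$\varpi$.
\begin{enumerate}
\item The equations of step $s$ say that the $\theta_s$-entry $h_s$ of $\widetilde N_s$ vanishes, and that each auxiliary coordinate vanishes. The exception is that for $e=1$ the coordinate of degree $p-1$ in the $\beta$-entry is a constant times the $\beta$-entry of $\widetilde N_s$.
\item When the equations for the auxiliary coordinates hold, the off-diagonal entries of $N_s(0)$ vanish outside $R_s$. Its diagonal is $\nu(s)$ for $s$ long and $0$ for $s$ short. If $\langle\nu(s),\beta\rangle=m_s$, its $\beta$-entry is a nonzero constant times that of $\widetilde N_s$.
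\item Let $s$ be twisted with $\langle\nu(s),\theta_s\rangle=2m_s$, and let all matrices be upper triangular. Then the $\theta_s$-entry of $N_s(0)$ is a nonconstant affine function of the coordinate of degree $m_s$ in the $\theta_s$-entry of $Q_s$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e\ge2$. We have $c\in\cO[[u^p]]^\times+I_{p-1}$. So at a long step the entries of $N_s^-$ lie in
\[
u^{p-1}\cO[[u^p]]+I_{p-1+(p-1)/e}.
\]
Division with remainder by $v_s^m$ takes $I_r$ to $I_{r-m/e}$, and the steps $(i,j)$ divide by at most $e+2p-2$ linear factors in total. Since $p-2-(p-1)/e\ge1$, the second summand contributes to $I_1\subset\varpi\Lambda$. Its contribution to the equations is divisible by $\varpi$. So modulo $\varpi$ we may compute with power series, and $N_s^-\in u^{p-1}M_3(\F[[u^p]])$ at long steps.

Parts (1) and (2) can now be read off from \eqref{eq:N}. At a long step, the equation of degree $m-1$ with $p\nmid m$ kills the coordinate of degree $m$, and the equation of degree $p-1$ is $h_s=0$. In (3) the step is $(i,2)$. The derivative term contributes the coordinate with coefficient $1$. Conjugation contributes nothing, because the two relevant diagonal entries of $N_{s-1}(0)$ agree.

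Let $e=1$, and put $v=u-p$ and $\cD=\cO[[v,v^p/p]]$. Then $\cD\subset\cO+\cO v+I_2\subset\Lambda$. We have $c=(u^p/p-1)^{-1}\in\cD^\times$, $\varphi(\Lambda)\subset\cO+p\cD$ and $Q_s^+\in1+pM_3(\cD)$. Hence
\[
\Xi_s\in Q_s^{-1}\frac{dQ_s}{du}+cu^{p-1}\widetilde N_s+pu^{p-1}M_3(\cD).
\]
The first term is divisible by $p$ in degrees at most $p-1$. So the multiple of $cu^{p-1}$ which we subtract is congruent to $h_s$ modulo $p$, and the middle term is absorbed into the last one in the $\theta_s$-entry. Since
\[
u^{p-1}\cD\subset p\cO[v]+v^{p-1}\cD,\qquad pu^{p-1}\cD\subset p\cO[v]+v^{2p-1}\cD,
\]
we get $N_s\in M_3(\cD)$, the integrality of the equations, and (2). Part (1) follows on using $u^{p-1}\equiv v^{p-1}-pv^{p-2}\pmod{p^2}$.

In (3), call the coordinate $a$. Its derivative contributes $pav^{p-1}$, so the subtraction adds a unit multiple of $pacu^{p-1}$ to the $\theta_s$-entry. The coefficient of $v^{2p-1}$ in this is a unit times $a$. Conjugation again contributes nothing.
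\end{proof}

Consider a point modulo $\varpi$ at which all $Q_s$ are upper triangular. Let $\mathcal T$ be the linear part of one period of the truncated recursion. The determinant of $1-\mathcal T$ is invariant under conjugation by $T$, while the coordinates of the $Q_s$ have positive weights. So it equals its value at $Q_s=1$. This value has the form $\prod_\beta P_\beta(t^\beta)$, for polynomials $P_\beta$ with $P_\beta(0)=1$.

Hence for general $t$ there is a unique periodic solution over the formal neighbourhood of the point, and it is integral. The equations therefore cut out a formal scheme $\Sigma$ over $\cO$. On the upper triangular locus modulo $\varpi$, the solution is upper triangular, and it extends regularly to $t^{\alpha_1}=t^{\alpha_2}=0$.

\begin{lem}\label{lem:kisin}
Let $t$ be general.
\begin{enumerate}
\item An $\cO$-point of $\Sigma$ is the chain of a lattice in a crystalline representation with weights $\mu(i,j)$, whose reduction lies in $\cP(F(\lambda^\iota))$.
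\item An $\Fpbar[\epsilon]$-point of $Y$ deforming the closed point of $\Sigma$ has bases of the above form and satisfies the equations, once we allow one further change of basis per period, congruent to $1$ modulo $\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[\S\S1.2, 1.3, 2.1]{Kis06}, a Breuil--Kisin module comes from a $G_{K_\infty}$-stable lattice in a crystalline representation if and only if its Frobenius-equivariant connection, regular at $u=0$, has at most simple poles along $E(u)=0$.

For (1), it remains to show that the lattice and the flag are $G_K$-stable. Let $A'\subset A$ be the images of $\cO[[G_{K_\infty}]]$ and $\cO[[G_K]]$ in the endomorphisms of the representation. The residual characters are distinct on $G_{K_\infty}$. So $A'$ contains idempotents which write $A=\bigoplus A_{lm}$ with $A_{ll}=\cO$. If $A'\ne A$, then by Nakayama's lemma some $A'_{lm}$ with $l\ne m$ does not generate $A_{lm}$ modulo $\varpi A_{lm}+A_{ln}A_{nm}$, where $n$ is the third index. This gives a nonsplit extension of $\chi_m$ by $\chi_l$ which splits on $G_{K_\infty}$, contradicting Lemma~\ref{lem:H1}. So $A'=A$.

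For (2), lift the point to a reduced finite flat $\cO$-algebra. Each step lies in the open Schubert cell of type $\mu(s)$, in which our $Q_s$ form a chart. If $e=1$, Lemma~\ref{lem:bounds}(2) shows that modulo $p$ the $\beta$-entry of $(Q_s^+)^{-1}\tau(Q_s^+)$ has valuation at least $b+\min(p,\langle\nu(s),\beta\rangle)$. Since $w(m)=m+b$ for $0<m<p$, the required coefficients are divisible by $p$.

A further change of basis preserves $M_3(\Lambda)$, so the truncated recursion still has a unique periodic solution, also after inverting $p$. Kisin's connection is a solution, and it satisfies the equations.
\end{proof}

\subsection{Solutions modulo $p$}
We first work on the upper triangular locus. If $N_{s-1}(0)$ has diagonal $(d_1,d_2,d_3)$ and entries $N_{lm}$, and $Q_s(0)$ has entries $x,y,z$, then
\begin{equation}\label{eq:conj}
\begin{gathered}
\widetilde N_{12}=N_{12}+(d_1-d_2)x,\qquad \widetilde N_{23}=N_{23}+(d_2-d_3)y,\\
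\widetilde N_{13}=N_{13}+N_{12}y+(d_1-d_3)z-x\widetilde N_{23}.
\end{gathered}
\end{equation}

By Lemma~\ref{lem:integral}(2), the $2\times2$ diagonal block of $N_s(0)$ belonging to $\alpha_{k(s)}$ is scalar after a twisted step, and it stays scalar through ordinary steps. So at a twisted step the equation $h_s=0$ follows from the others, and we omit it. At a twisted step, write $H_s$ for the $(1,3)$ entry of $\widetilde N_s$. Say that $N_s(0)$ is \emph{nondegenerate} if its other $2\times2$ diagonal block is not scalar.

We now construct a solution with $t^{\alpha_1}=t^{\alpha_2}=0$. There $N_1^-$ is a fixed diagonal matrix, so for $1\le s\le ef$ the equations of step $s$ do not involve the coordinates of later steps. We solve them in order. We describe the steps with $k(s-1)=1$; the others are dual.
\begin{itemize}
\item At step $1$, take $x=0$ and $z\ne0$ if $d_1\ne d_3$. Take $x\ne0$ if $d_1=d_3$.
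\item At an ordinary step, nondegeneracy of $N_{s-1}(0)$ lets us choose $y$ with $\widetilde N_{23}\ne0$. Then solve $h_s=0$ for $x$. The derivative in $x$ is nonzero, and $N_s(0)$ is nondegenerate by Lemma~\ref{lem:integral}(2).
\item At a later twisted step $y=0$, and nondegeneracy lets us choose $x$ and $z$ with $H_s\ne0$.
\end{itemize}
At each twisted step $N_s(0)$ can be made nondegenerate. This is automatic from its diagonal if $\langle\nu(s),\theta_s\rangle<2m_s$, and otherwise follows from Lemma~\ref{lem:integral}(3).

At the resulting point, the equations have independent differentials along the fibre over $t$. So near it the solutions form a variety $\cV$ of dimension $3ef+3$, smooth over the space of $t$. We shrink $\cV$ so that it is irreducible and $H_s\ne0$ at the twisted steps other than step $1$.

We next compute all first order deformations of a point of $\cV$ with general $t$, triangular or not. Let $\be_1,\be_2,\be_3$ be the basis of $L_{s-1}/u$, reordered so that $\nu(s-1)$ is decreasing. Let $\bff_1,\bff_2,\bff_3$ be the columns of $Q_s(0)$, reordered so that $\nu(s)$ is decreasing. The two flags which these bases define depend only on the chain. Let $\delta_s$ be the $(k(s),k(s)+1)$ entry of $N_s(0)$ in the reordered basis. It vanishes on $\cV$.

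Again let $k(s-1)=1$. Up to a scalar matrix, we have
\[
N_{s-1}(0)=\bv\otimes\be_3^*+\delta_{s-1}\,\be_1\otimes\be_2^*
\]
for some vector $\bv$. So the equation $h_s=0$ reads
\begin{equation}\label{eq:hess}
\bff_1^*(\bv)\,\be_3^*(\bff_3)+\delta_{s-1}\,\bff_1^*(\be_1)\,\be_2^*(\bff_3)=0.
\end{equation}

If $s$ is ordinary, then $\be_3^*(\bff_3)$ is a unit. So $\bff_1^*(\bv)$ is a multiple of $\delta_{s-1}$. The same is then true of $\delta_s$, which is a constant times $\bff_1^*(N_{s-1}(0)\bff_2)$.

If $s$ is twisted, put $\eta_s=\be_3^*(\bff_3)$. On $\cV$ we have $\eta_s=0$, $\bff_1^*(\bv)=H_s$ and $\bff_2^*=\be_3^*$. So to first order, \eqref{eq:hess} makes $H_s\eta_s$ a multiple of $\delta_{s-1}$. Also $\delta_s$, which is a constant times $\bff_2^*(N_{s-1}(0)\bff_3)$, is a constant times $(d_3-d_1)\eta_s$.

Going once around the period, we obtain $\Delta\eta_1=0$, where
\[
\Delta=t^{\alpha_2}(t^{\alpha_1}N_{13}-xN_{23})+(d_1-d_3)(z+\rho C).
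\]
Here $d_l$ and $N_{lm}$ belong to $N_0(0)$, the coordinates $x,z$ belong to step $1$, and $C$ is regular on $\cV$. The factor $\rho$ is $t^{\alpha_1}$ if step $0$ is ordinary, and $t^{-\alpha_1}x^2$ if it is twisted.

The function $\Delta$ is not identically zero. If $d_1=d_3$, then $xN_{23}\ne0$ at our base point, by nondegeneracy. If $d_1\ne d_3$, restrict to the locus $x=0$, which is smooth over the space of $t$, and use $z\ne0$.

\begin{proof}[Proof of Proposition~\ref{prop:typeII}]
Replace $\cV$ by the dense open subset where $t$ is general and $\Delta\ne0$. Then $\eta_s=\delta_s=0$ for every first order solution.

On $\Sigma$, $\eta_s$ is the constant term of the one entry of $Q_s$ below the diagonal. The other coordinates of that entry vanish by Lemma~\ref{lem:integral}(1). So the tangent space of $\Sigma$ modulo $\varpi$ is that of $\cV$. Its dimension $3ef+3$ is the number of coordinates minus the number of equations. Hence $\Sigma$ is formally smooth over $\cO$. By Lemma~\ref{lem:kisin}(1), each closed point of $\cV$ gives a member of $\cP(F(\lambda^\iota))$ with $R^\lambda\ne0$.

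For each positive root, the non-auxiliary coordinates of step $s$ sit at the exponents among $n_s^-$ and $n_s^-+m_s$ which are less than $n_s$. Transported to a common step, these exponents increase strictly with $s$; across a drop in level this holds by admissibility. So they lie in distinct negative orbits. Up to conjugation by $T$, these coordinates can therefore be recovered from the $\varphi$-module and its flag, and generically they leave finitely many choices for the auxiliary ones. As $\cV$ and $\cP$ have the same dimension, every general point of $\cP$ arises from $\cV$.

By Lemma~\ref{lem:smooth}, it remains to check that an $\Fpbar[\epsilon]$-point of $Y$ is triangular. By Lemma~\ref{lem:kisin}(2) it satisfies $\eta_s=0$. Consider the lifts of the flag of $L_s$ which agree modulo $u$ with the flag of the reordered basis in its plane if $k(s)=1$, and in its line if $k(s)=2$. Such a lift passes the next step: for a twisted step this is the condition $\eta=0$. The induced lift again has this property.

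So one period gives an affine self-map of this space of lifts. On the graded piece for $-\beta$, its linear part acts by $\varphi_t^f$ on a lattice which it preserves, so on series with nonnegative exponents. Since $t^\beta\ne1$, there is a fixed point, as required.
\end{proof}

\section{The Breuil--M\'ezard cycles}\label{sec:BM}
We have shown that the left side of Theorem~\ref{thm:crys} is at most the right side, and that all the terms with $P=\varnothing$ occur. We now use patching to finish the proof of that theorem, and to pass to the cycles $\cZ_\sigma$.

\subsection{Patching}
We use the following output of \cite[\S5.5, Cor.~A.7]{EG14}, combined with \cite[Thm.~4.4.1]{BLGGT} as in \cite{GK}. It applies because $p\nmid6$ and every $\rbar$ has a potentially diagonalisable lift of regular weight \cite[Thm.~6.4.4]{EG23}. Write $\sigma(\tau)$ for the type attached to an inertial type $\tau$, and $R^{\lambda,\tau}$ for the corresponding potentially crystalline deformation ring.

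\begin{thm}\label{thm:patch}
For each $\rbar$ there are an integer $g\ge1$ and an additive map $z$ from mod~$p$ representations of $\GL_3(\cO_K)^g$ to effective rational cycles on the $g$-th power of the framed deformation space of $\rbar$, with the following property. If $W$ is the reduction of $\bigotimes_{v=1}^gV(\lambda_v)\otimes\sigma(\tau_v)$, then $z(W)$ is the cycle of the special fibre of a union of irreducible components of $\operatorname{Spec}\widehat\bigotimes_vR^{\lambda_v,\tau_v}$. This union contains every product of potentially diagonalisable components.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:crys}]
Let $\rbar$ be a general point of $\cP(F(\lambda'))$. By Proposition~\ref{prop:typeI} it has an ordinary crystalline lift of Hodge type $\lambda'$, and such a lift is potentially diagonalisable. So $z(V(\lambda')^{\otimes g})\ne0$.

For nonempty $P'$, the upper bound already proved shows that $\rbar$ has no crystalline lift of Hodge type $(\lambda')^{P'}$. Hence $z$ kills every Jordan--H\"older factor of $V(\lambda')^{\otimes g}$ other than $F(\lambda')^{\otimes g}$, and so
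\begin{equation}\label{eq:own}
z(F(\lambda')^{\otimes g})\ne0.
\end{equation}
Taking $\lambda'=\lambda^P$, we find that $z(V(\lambda)^{\otimes g})\ne0$, so $R^\lambda\ne0$. If $P\ne\varnothing$, then $\cS(F(\lambda^P))=\{F(\lambda^P)\}$. So all the remaining terms occur.
\end{proof}

We use the following results of \cite[Thms.~1.1, 1.3, Rem.~1.4(1)]{BLL}, the second of which is due to Dotto.
\begin{itemize}
\item All points of the rings $R^{0,\tau}$ are potentially diagonalisable.
\item The reductions of the $\sigma(\tau)$ span the rational Grothendieck group of mod~$p$ representations.
\item The cycle of $R^{0,\tau}/\varpi$ is the pullback of $\sum_\sigma[\overline\sigma(\tau):\sigma]\,\cZ_\sigma$.
\end{itemize}
Together they show that $z(\bigotimes_v\sigma_v)$ is the pullback of $\prod_v\cZ_{\sigma_v}$. In particular, \eqref{eq:own} gives $\cZ_\sigma\ge\cX(\sigma)$ for all $\sigma$.

Put
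\[
D_\lambda=[\cX^\lambda]-\sum_P\cZ_{F(\lambda^P)}.
\]
By Theorem~\ref{thm:crys} and induction on the number of upper indices, Theorem~\ref{thm:main} follows once we show that $D_\lambda=0$ for all $\lambda$.

Apply Theorem~\ref{thm:patch} with $V(\lambda)$ in one factor, and in the others a type $\tau$ with $R^{0,\tau}\ne0$. (Such a type exists, since $z\ne0$.) As $[\cX^\lambda]$ is multiplicity free, we find that $D_\lambda$ is effective. Moreover, at each point of $\cX^\lambda$ it is the cycle of the special fibre of a union of components of $\operatorname{Spec}R^\lambda$ \emph{with no potentially diagonalisable point}.

So $D_\lambda$ contains no $\cX(F(\lambda^P))$, and by Proposition~\ref{prop:typeI} it contains no component labelled by an ordinary element of $\cS(F(\lambda))$. For nonconstant $\iota$, the weight $\lambda^\iota$ has no upper index and no admissible function. By Theorem~\ref{thm:crys} again,
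\begin{equation}\label{eq:D}
D_\lambda=\sum_{\iota\in I}[\cX^{\lambda^\iota}]
\end{equation}
for some set $I$ of nonconstant admissible functions.

\subsection{Equivariant multiplicities}

\begin{lem}\label{lem:vanish}
The Brauer character of $\bigoplus_{\iota\in I}V(\lambda^\iota)$ vanishes on the regular elements of $T(k)$.
\end{lem}

\begin{proof}
Let $\rbar$ be diagonal, equal to $\chi$, with $\chi_\beta\ne1,\epsbar$ for all roots $\beta$. The restriction $\chi|_{I_K}$ is arbitrary. The torus $T$ acts on the framed deformation ring by conjugation.

Choose eigenvectors $x_1,\dots,x_{6ef+6}$ lifting a basis of the part of nonzero weight of the cotangent space. They cut out the diagonal lifts. Let $t_1,t_2,t_3$ be the diagonal entries of the image of a fixed Frobenius lift, minus their Teichm\"uller values. A family of characters of bounded height over a reduced $\F$-algebra is constant on inertia. So every crystalline deformation ring of $\rbar$ is finite over $\cO[[t,x]]$, with support of codimension $3ef$.

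For a union $\operatorname{Spec}A$ of components of such a ring, take the Euler characteristic of the Koszul complex of $(t,x)$ on $A$, in the representation ring of $T$. By flatness it is the same on the generic and special fibres. On the special fibre it vanishes to order at least $3ef$ at the identity. Its term of degree $3ef$ is the multidegree, which is an additive function of the cycle of $A/\varpi$ \cite[Ch.~8]{MS}.

On the generic fibre it is a sum over the diagonal lifts with $t=0$. For Hodge type $\lambda'$, such a lift is given by permutations $w_{i,j}$ of the Hodge--Tate weights $\mu'(i,j)$ with $\prod\omega_i^{w_{i,j}\mu'(i,j)}=\chi|_{I_K}$. It is a smooth point. For each root $\beta$, the dimension of $H^1_f$ is the number of embeddings at which the corresponding Hodge--Tate weight is positive. So up to a universal sign, the lift contributes $\prod\operatorname{sgn}(w_{i,j})\cdot(\alpha_1\alpha_2\theta)^{ef}$.

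Let $\mathsf d_i$ be the Weyl denominator at $\kappa_i$. By the Weyl character formula, the multidegree of $[\cX^{\lambda'}]$ is $\pm(\alpha_1\alpha_2\theta)^{ef}$ times the coefficient of $\chi|_{I_K}$ in $\operatorname{ch}V(\lambda')\cdot\prod_i\mathsf d_i^{\,e}$, viewed as a virtual character of $T(k)$. The multidegree of $D_\lambda$ is zero, because its components have no diagonal points. The lemma now follows from \eqref{eq:D}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $I\ne\varnothing$, so that $f\ge2$. Twist so that $\mu(i,1)_3=0$, and write $\mu(i,1)_1=p+g_i$ with $1\le g_i\le p$. For $\iota\in I$, the entries of $\lambda^\iota(i)+\theta$ are three of the numbers $g_i+1$, $g_i$, $1$, $0$. At the element $(s,1,s^{-1})$, the character of $V(\lambda^\iota(i))$ is
\[
\frac{[g_i][g_i\pm1]}{[1][2]},\qquad\text{where }[m]=s^{m/2}-s^{-m/2}.
\]
The sign is $-$ exactly when $\iota(i)\ne\iota(i+1)$, and this happens for an even number of $i$.

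Suppose first that $g_{i_0}\le p-2$ for some $i_0$. Choose $s\in k^\times$ whose Brauer lift at $\kappa_{i_0-1}$ is $\exp(2\pi\sqrt{-1}/(p^f-1))$. Every $[m]$ which occurs is $2\sqrt{-1}\sin\bigl(\pi mp^r/(p^f-1)\bigr)$, with either $r\le f-2$ and $1\le m\le p+1$, or $r=f-1$ and $1\le m\le p-1$. These sines are positive. So every summand in Lemma~\ref{lem:vanish} is positive at the regular element $(s,1,s^{-1})$, a contradiction.

Otherwise every $g_i$ is $p-1$ or $p$. Multiply the character by $\prod_i\mathsf d_i$. Let $x_i$ be the triple of eigenvalues at $\kappa_i$, and in each Weyl numerator replace $x_i^{g_i}$ by $x_{i-1}x_i^{g_i-p}$. We obtain a Laurent polynomial in the $x_i$ which vanishes on $T(k)$, and all of whose exponents lie in $\{-1,0,1,2\}$. Since $p\ge5$, distinct monomials of this kind give distinct characters of $T(k)$. So the Laurent polynomial is zero.

Substitute $x_i=(\exp(a_i),1,\exp(-a_i))$, divide by the denominators, and let the $a_i$ tend to $0$ with the ratios $r_i=a_{i-1}/a_i$ fixed. After cancelling a common factor, we find that
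\[
\sum_{\iota\in I}\ \prod_i(r_i+g_i-p\pm1)=0\qquad\text{whenever }\prod_ir_i=1.
\]
The left side has degree one in each $r_i$, so it equals $\#I\cdot(\prod_ir_i-1)$, whose constant term is negative. But each factor $g_i-p+1$ is nonnegative, and each product contains an even number of the negative factors $g_i-p-1$. So the constant term is nonnegative, a contradiction.

Hence $I=\varnothing$ and $D_\lambda=0$.
\end{proof}

\begin{thebibliography}{LLLM22}

\bibitem[Bar20]{Bar20} R.~Bartlett, \emph{On the irreducible components of some crystalline deformation rings}, Forum Math. Sigma \textbf{8} (2020).

\bibitem[Bar24]{Bar24} R.~Bartlett, \emph{Degenerating products of flag varieties and applications to the Breuil--M\'ezard conjecture}, Selecta Math. \textbf{30} (2024).

\bibitem[BGK]{BGK} B.~Bhatt, T.~Gee, and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

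\bibitem[BLGGT]{BLGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, and R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014).

\bibitem[BLL]{BLL} R.~Bartlett, B.~V. Le Hung, and B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.

\bibitem[CEGM]{CEGM} F.~Calegari, M.~Emerton, T.~Gee, and L.~Mavrides, \emph{Explicit Serre weights for two-dimensional Galois representations}, Compos. Math. \textbf{153} (2017).

\bibitem[CEGS]{CEGS} A.~Caraiani, M.~Emerton, T.~Gee, and D.~Savitt, \emph{Moduli stacks of two-dimensional Galois representations}, arXiv:1908.07019.

\bibitem[EG14]{EG14} M.~Emerton and T.~Gee, \emph{A geometric perspective on the Breuil--M\'ezard conjecture}, J. Inst. Math. Jussieu \textbf{13} (2014).

\bibitem[EG23]{EG23} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. \textbf{215}, Princeton University Press, 2023.

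\bibitem[FL]{FL} T.~Feng and B.~V. Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard conjecture}, arXiv:2310.07006.

\bibitem[GG]{GG} T.~Gee and D.~Geraghty, \emph{Companion forms for unitary and symplectic groups}, Duke Math. J. \textbf{161} (2012).

\bibitem[GHS]{GHS} T.~Gee, F.~Herzig, and D.~Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. \textbf{20} (2018).

\bibitem[GK]{GK} T.~Gee and M.~Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi \textbf{2} (2014).

\bibitem[GLS]{GLS} T.~Gee, T.~Liu, and D.~Savitt, \emph{The Buzzard--Diamond--Jarvis conjecture for unitary groups}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[Her]{Her} F.~Herzig, \emph{The weight in a Serre-type conjecture for tame $n$-dimensional Galois representations}, Duke Math. J. \textbf{149} (2009).

\bibitem[Kis06]{Kis06} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Algebraic geometry and number theory, Progr. Math. \textbf{253}, Birkh\"auser, 2006.

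\bibitem[Kis08]{Kis08} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem[LLLM18]{LLLM18} D.~Le, B.~V. Le Hung, B.~Levin, and S.~Morra, \emph{Potentially crystalline deformation rings and Serre weight conjectures: shapes and shadows}, Invent. Math. \textbf{212} (2018).

\bibitem[LLLM22]{LLLM22} D.~Le, B.~V. Le Hung, B.~Levin, and S.~Morra, \emph{Serre weights for three-dimensional wildly ramified Galois representations}, arXiv:2202.03303.

\bibitem[MS]{MS} E.~Miller and B.~Sturmfels, \emph{Combinatorial commutative algebra}, Grad. Texts in Math. \textbf{227}, Springer, 2005.

\end{thebibliography}
\end{document}
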